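\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cY{\mathcal{Y}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\conj}[1]{\overline{#1}}
\newcommand{\eee}{\mathrm e}
\newcommand{\dd}[1]{\frac{\mathrm d}{\mathrm d #1}}
\newcommand{\dist}{\operatorname{dist}}

\title{Construction of type II blow-up solutions \\ for the energy-critical NLS in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

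\begin{document}

\begin{abstract}
We construct solutions of the focusing energy-critical nonlinear Schr\"odinger equation in space dimension $5$ which blow up in finite time and stay bounded in the energy space. The blow-up points form an arbitrary finite set, and the asymptotic profile is an arbitrary $H^4$ function which does not vanish on this set. At each point one ground state concentrates at scale comparable to $t^2$, where $t$ is the distance to the blow-up time, and its phase is orthogonal to the phase of the profile. For one bubble, we prove that no other rate or phase can occur with such a profile. No symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
This paper is about the equation
\begin{equation}\label{eq:nls}
i\partial_t u+\Delta u+f(u)=0,\qquad f(u):=|u|^{\frac43}u,\qquad x\in\bR^5,
\end{equation}
which is the case $N=5$ of the focusing Schr\"odinger equation with the nonlinearity $|u|^{\frac4{N-2}}u$. By Cazenave and Weissler \cite{CW}, it is locally well-posed in $H^1(\bR^5)$; the facts that we need are collected in Appendix~\ref{sec:cauchy}. The flow preserves the $L^2$ norm and the \emph{energy}
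\[
E(u):=\int_{\bR^5}\frac12|\nabla u|^2-F(u),\qquad F(u):=\frac3{10}|u|^{\frac{10}3}.
\]
The rescaling $v_\lambda(x):=\lambda^{-\frac32}v(x/\lambda)$ changes neither the energy nor the $\dot H^1$ norm. For this reason a bound in $H^1$ does not guarantee that a solution can be continued. A solution which ceases to exist in finite time in spite of such a bound is said to undergo \emph{type II blow-up}.

The expected mechanism is the concentration of the \emph{ground state} of Aubin \cite{Aubin} and Talenti \cite{Talenti},
\[
W(x):=\Big(1+\frac{|x|^2}{15}\Big)^{-\frac32},\qquad \Delta W+f(W)=0.
\]
The stationary solutions $\eee^{i\theta}W_\lambda(\cdot-z)$ are called \emph{bubbles}. Kenig and Merle \cite{KM} in the radial case, and Killip and Visan \cite{KV} in general, proved that solutions with energy and $\dot H^1$ norm smaller than those of $W$ scatter. Radial solutions of energy $E(W)$ were studied by Duyckaerts and Merle \cite{DM}.

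Above this threshold, concentrating solutions have been found in several dimensions. For $N=3$, Ortoleva and Perelman \cite{OP} obtained concentration in infinite time, and Schmid \cite{Schmid} in finite time. For $N\geq7$, Jendrej \cite{J-nls} constructed a radial solution made of two bubbles and no radiation, in which one bubble concentrates on top of the other in infinite time. Jendrej, Li and Xu \cite{JLX} recently did the same for $N=6$, where the rate is exponential. For equivariant Schr\"odinger maps, see Merle, Rapha\"el and Rodnianski \cite{MRR}, Perelman \cite{Perelman} and Yin \cite{Yin}.

In dimension $5$, type II blow-up on a regular profile is known for two related equations. Jendrej \cite{J-wave} obtained it for the radial wave equation, with $\lambda\sim t^4$. Del Pino, Musso and Wei \cite{dPMW} obtained it for the heat equation, at several points, with $\lambda\sim t^2$. See also Jendrej and Martel \cite{JM} for waves concentrating at several points in infinite time. To our knowledge, no type II blow-up solution of \eqref{eq:nls} has been constructed before.

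\subsection{Main results}
We put the blow-up time at $t=0$ and consider solutions defined for small $t>0$. The symmetry $u(t)\mapsto\conj{u(T-t)}$ gives the corresponding statements for forward blow-up. Set
\[
\kappa:=\frac{8}{15\pi}.
\]

\begin{mainthm}\label{thm:exist}
Let $u_0^*\in H^4(\bR^5;\bC)$ and let $x_1,\ldots,x_K\in\bR^5$ be distinct points such that $u_0^*(x_k)\neq0$ for all $k$. There exist $T_0>0$, a solution $u\in C((0,T_0];H^1)$ of \eqref{eq:nls} and continuous functions $z_k(t)=x_k+O(t^{1/2})$ such that
\begin{equation}\label{eq:main}
\lim_{t\to0^+}\Big\|u(t)-u_0^*-\sum_{k=1}^K\frac{iu_0^*(x_k)}{|u_0^*(x_k)|}\,W_{(\kappa|u_0^*(x_k)|t)^2}(\cdot-z_k(t))\Big\|_{H^1}=0.
\end{equation}
\end{mainthm}

\begin{mainthm}\label{thm:rigid}
Let $u_0^*\in H^4(\bR^5;\bC)$ and $u_0^*(x_1)\neq0$. Let $u\in C((0,T_0];H^1)$ be a solution of \eqref{eq:nls} such that
\[
\lim_{t\to0^+}\big\|u(t)-u_0^*-\eee^{i\theta(t)}W_{\lambda(t)}(\cdot-z(t))\big\|_{H^1}=0
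\]
for some functions $\theta(t)\in\bR$, $\lambda(t)\to0^+$ and $z(t)\to x_1$. Then
\[
\lim_{t\to0^+}\frac{\lambda(t)}{t^2}=\kappa^2|u_0^*(x_1)|^2,\qquad\lim_{t\to0^+}\eee^{i\theta(t)}=\frac{iu_0^*(x_1)}{|u_0^*(x_1)|}.
\]
\end{mainthm}

\begin{remark}
The solution in Theorem~\ref{thm:exist} is bounded in $H^1$ and has no strong limit at $t=0$. Its energy is $E(u_0^*)+KE(W)$. With $K=1$ and $u_0^*$ small, we obtain type II blow-up at energies arbitrarily close to $E(W)$, for solutions which stay arbitrarily close to the family of bubbles near the blow-up time.
\end{remark}

\begin{remark}
The profile $u_0^*=W$ is allowed, with any choice of the points $x_k$. The solution then consists of $K+1$ bubbles and no radiation. A heuristic argument in \cite{JLX} suggests that the pure two-bubbles of \cite{J-nls,JLX}, which are global in one time direction, have no counterpart for $N\leq5$. We see that for $N=5$ a counterpart exists if the concentration is allowed to end in finite time.
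\end{remark}

\begin{remark}
Formally, a bubble placed on a regular background obeys $\lambda'=c\lambda^{\frac{N-4}2}$ when $W\in L^2$, that is for $N\geq5$. Dimension $5$ is the only one in this range where this law reaches $\lambda=0$ in finite time.
\end{remark}

\begin{remark}
For equivariant wave maps, a construction together with a classification of the rate in terms of the profile was obtained by Jendrej, Lawrie and Rodriguez \cite{JLR}. We prove Theorem~\ref{thm:rigid} only for one bubble. We do not address uniqueness, stability, or profiles which vanish at a blow-up point.
\end{remark}

\subsection{Outline of the proof}
Let $u^*(t)$ be the solution with data $u_0^*$. We write $u$ as the sum of $u^*$, of $K$ bubbles and of a remainder $g$. Let $\lambda_k$ be the scale of the $k$-th bubble and $\varphi_k$ the deviation of its phase from the value in \eqref{eq:main}.

The central idea comes from \cite{J-nls}. The remainder is not estimated through its own equation. Instead, the conservation of energy gives, up to negligible terms,
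\begin{equation}\label{eq:outline}
\|\nabla g\|_{L^2}^2+\sum_k c_k\lambda_k^{3/2}\sin\varphi_k\leq0,\qquad c_k>0,
\end{equation}
and a localized virial correction gives a \emph{lower} bound on the phase. (Such corrections go back to Rapha\"el and Szeftel \cite{RS}.) This mechanism is well suited to several bubbles. Once each $\varphi_k$ is bounded from below, the single inequality \eqref{eq:outline} bounds $g$ and all the phases. The resulting bound on $g$ makes the velocities of the bubbles integrable in time. Since $u^*$ is not stationary, we use the energy relative to $u^*$, as was done for waves in \cite{J-speed}.

The main obstacle is that $W\notin\dot H^{-1}$. The orthogonality conditions of \cite{J-nls} are then incompatible with coercivity, and local orthogonality conditions produce modulation equations with errors linear in $g$. In dimension $6$ the defect is logarithmic, and it was handled in \cite{JLX} by correcting the parameters. Here it is a power of $\lambda$. We introduce a second, slowly varying scale and phase, which are \emph{nonlinear} functionals of $u-u^*$. The scale is given by the mass in a ball of radius of order $\lambda^{9/20}$, and the phase by requiring that a virial expression on this ball vanish. The two reference bubbles differ by much more than $g$, but both are stationary solutions, so their difference enters only quadratically. This leads to Proposition~\ref{prop:slow}, on which both theorems rest.

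Theorem~\ref{thm:exist} then follows by the compactness method of Merle \cite{Merle} and Martel \cite{Martel}, with a topological choice of the unstable components as in \cite{CMM,J-nls}. For Theorem~\ref{thm:rigid}, we apply Proposition~\ref{prop:slow} on time intervals where $\lambda$ is comparable to its past maximum.

\subsection{Notation}
For $a,b\in\bC$ we write $a\cdot b:=\Re(\conj ab)$, and $\la v,w\ra:=\int v\cdot w$. All function spaces are regarded as real vector spaces. We set $\|v\|_\cE:=\|\nabla v\|_{L^2}$, $\Lambda:=\frac32+x\cdot\nabla$ and $m_0:=\|W\|_{L^2}^2$. Direct computation gives $m_0=\frac{3\pi}{16}15^{5/2}|S^4|$ and $\int W^{7/3}=3\cdot15^{3/2}|S^4|$, hence
\begin{equation}\label{eq:kappa}
\int W^{7/3}=2\kappa m_0.
\end{equation}
The profile and the points are fixed, and constants may depend on them. We define $b_k>0$ and $\theta_k^*$ by
\[
b_k:=\kappa|u_0^*(x_k)|,\qquad \eee^{i\theta_k^*}:=\frac{iu_0^*(x_k)}{|u_0^*(x_k)|}.
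\]
The solution $u^*$ with $u^*(0)=u_0^*$ is given by Lemma~\ref{lem:background} on an interval $[0,T^*]$. On this interval, $u^*$ and $\nabla u^*$ are bounded, $u^*$ is uniformly continuous and tends to $0$ uniformly as $|x|\to\infty$, and $\partial_tu^*\in L^2_tL^\infty_x$.

\section{Variational estimates}
\subsection{Linearization near a ground state}
The map $f:\bC\to\bC$ is of class $C^2$ in the real sense. Its differential $f'(a)$ is symmetric, and
\begin{equation}\label{eq:euler}
f'(a)a=\tfrac73f(a),\qquad f'(a)(ia)=if(a).
\end{equation}

\begin{lemma}
For all $a,b\in\bC$,
\begin{align}
|f(a+b)-f(a)-f(b)|&\lesssim|a|^{\frac43}|b|+|a||b|^{\frac43},\label{eq:p1}\\
|f(a+b)-f(a)-f'(a)b|&\lesssim|a|^{\frac13}|b|^2+|b|^{\frac73},\label{eq:p2}\\
|F(a+b)-F(a)-F(b)-f(a)\cdot b-f(b)\cdot a|&\lesssim|a|^{\frac43}|b|^2.\label{eq:p3}
\end{align}
If $a$ stays in a bounded set, then
\begin{equation}\label{eq:p4}
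|f(a+b)-f(a)-f(b)-f'(b)a|\lesssim|b|.
\end{equation}
\end{lemma}
\begin{proof}
Inequality \eqref{eq:p2} is Taylor's formula. For \eqref{eq:p1} and \eqref{eq:p3}, expand around whichever of $a$, $b$ has the larger modulus. For \eqref{eq:p4}, use \eqref{eq:p1} if $|b|\leq1$, and \eqref{eq:p2} with $a$ and $b$ exchanged if $|b|\geq1$.
\end{proof}

Let $\cL h:=-\Delta h-f'(W)h=L^+\Re h+iL^-\Im h$, where
\[
L^+:=-\Delta-\tfrac73W^{\frac43},\qquad L^-:=-\Delta-W^{\frac43}.
\]
We use the following known facts. On $\dot H^1$, the form of $L^-$ is nonnegative with kernel $\bR W$, and the form of $L^+$ has Morse index one and kernel spanned by $\Lambda W,\partial_1W,\ldots,\partial_5W$; see \cite{Rey,BE}. There exist $\nu>0$ and nonzero real radial Schwartz functions $\cY^{(1)},\cY^{(2)}$ with
\[
L^+\cY^{(1)}=-\nu\cY^{(2)},\qquad L^-\cY^{(2)}=\nu\cY^{(1)};
\]
see \cite[Section 7]{DM}. The functions $\alpha^\pm:=\cY^{(2)}\pm i\cY^{(1)}$ therefore satisfy
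\begin{equation}\label{eq:alpha}
\la\alpha^\pm,-i\cL h\ra=\pm\nu\la\alpha^\pm,h\ra,
\end{equation}
and are orthogonal to $iW$, $\Lambda W$ and $\partial_jW$. We fix $Z_0,\ldots,Z_6\in C_c^\infty$ biorthogonal to the basis $(iW,\Lambda W,\partial_1W,\ldots,\partial_5W)$ of the kernel of $\cL$, and we set
\[
\Pi(h):=\sum_{l=0}^6\la Z_l,h\ra^2+\la\alpha^+,h\ra^2+\la\alpha^-,h\ra^2.
\]

\begin{lemma}\label{lem:coer}
There exist $c\in(0,1)$ and $C>0$ such that, for all $h\in\dot H^1$,
\begin{equation}\label{eq:coer-loc}
\int_{|y|\leq\rho}|\nabla h|^2-\la f'(W)h,h\ra\geq c\int_{|y|\leq\rho}|\nabla h|^2-o(1)\|h\|_\cE^2-C\Pi(h),
\end{equation}
where $o(1)\to0$ as $\rho\to\infty$, uniformly in $h$.
\end{lemma}
\begin{proof}
We have $\la L^+\cY^{(1)},\cY^{(1)}\ra=-\la L^-\cY^{(2)},\cY^{(2)}\ra<0$. The orthogonal complement of $\cY^{(1)}$ for the form of $L^+$ is the hyperplane $\la\cY^{(2)},\cdot\ra=0$. Since the index is one, the form is nonnegative on this hyperplane and vanishes there only on its kernel. Thus $\la\cL h,h\ra>0$ if $h\neq0$ and $\Pi(h)=0$. The potential term is compact on $\dot H^1$, so the form is coercive on $\{\Pi=0\}$. This subspace has finite codimension, hence
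\[
\la\cL h,h\ra\geq c\|h\|_\cE^2-C\Pi(h).
\]
Apply this to $\phi h$, where $0\leq\phi\leq1$, $\phi=1$ for $|y|\leq\sqrt\rho$, $\phi=0$ for $|y|\geq\rho$ and $|\nabla\phi|\lesssim(|y|\log\rho)^{-1}$. By Hardy's inequality, $\|\phi h\|_\cE^2=\int\phi^2|\nabla h|^2+o(1)\|h\|_\cE^2$. The potential term and $\Pi$ change by $o(1)\|h\|_\cE^2$ when $\phi h$ is replaced by $h$. It remains to add $(1-c)\int_{|y|\leq\rho}(1-\phi^2)|\nabla h|^2\geq0$.
\end{proof}

\subsection{Coercivity of the energy near a multi-bubble}\label{ssec:setting}
Given parameters $(\theta_k,\lambda_k,z_k)$, let $S_kv:=\eee^{i\theta_k}v_{\lambda_k}(\cdot-z_k)$. For $u\in H^1$ and $t\in[0,T^*]$ we write
\begin{equation}\label{eq:decomp}
w:=u-u^*(t)=\sum_{k=1}^KQ_k+g,\qquad Q_k:=S_kW,\qquad h_k:=S_k^{-1}w-W,
\end{equation}
and we require
\begin{equation}\label{eq:orth}
\la Z_l,h_k\ra=0\qquad\text{for all }l\text{ and }k.
\end{equation}
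We use the abbreviations
\[
\lambda:=\max_k\lambda_k,\quad d:=\|g\|_\cE,\quad n:=\|w\|_{L^2},\quad\varphi_k:=\theta_k-\theta_k^*,\quad a_k^\pm:=\la\alpha^\pm,h_k\ra,
\]
and $a^\pm:=(a_k^\pm)_k\in\bR^K$. Until the end of Section~\ref{ssec:basic}, the quantity
\begin{equation}\label{eq:small}
t+\lambda+d+n+\max_k|z_k-x_k|
\end{equation}
is assumed to be small, and $o(1)$ tends to $0$ with it.

Outside a fixed small ball around $x_j$ we have $|Q_j|+|\nabla Q_j|\lesssim\lambda^{3/2}\la x\ra^{-3}$. Integrating separately over these balls and their complement gives, for $j\neq k$,
\begin{gather}
\int\big(|Q_j|^{\frac73}+|Q_j|^{\frac43}\big)|Q_k|+\big\||Q_j|^{\frac43}Q_k\big\|_{L^{10/7}}\lesssim\lambda^3,\qquad\big\||Q_j|^{\frac13}Q_k\big\|_{L^{5/2}}=o(1),\label{eq:cross}\\
\big\|\la y\ra^{-10}(h_k-S_k^{-1}g)\big\|_{L^{10/3}}\lesssim\lambda^3.\label{eq:hk}
\end{gather}

The derivatives of $S_k^{-1}w$ with respect to $\theta_k$, $\log\lambda_k$ and $z_k/\lambda_k$ are obtained by applying $-i$, $\Lambda$ and $\nabla$. By \eqref{eq:hk}, the Jacobian matrix of \eqref{eq:orth} in these variables is $\operatorname{diag}(-1,1,\ldots,1)+o(1)$. By the implicit function theorem, any parameters for which \eqref{eq:small} is small can be adjusted, in a locally unique way, so that \eqref{eq:orth} holds. The adjustment of these variables is $O(\max_l|\la Z_l,h_k\ra|)$. Along a solution, the parameters are of class $C^1$, because $w\in C^1(H^{-1})$.

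\begin{lemma}\label{lem:source}
We have
\begin{gather}
\Big\|f(w)-\sum_kf(Q_k)\Big\|_{L^1}+\|g\|_{L^{7/3}}^{7/3}\lesssim\lambda^2+n^2+d^3,\qquad\|w\|_{L^{7/3}}^{7/3}\lesssim\lambda^{\frac32}+n^2+d^3,\label{eq:L1}\\
\int\conj{f(Q_k)}\,u^*=2m_0b_k\lambda_k^{\frac32}\big(-\sin\varphi_k-i\cos\varphi_k+o(1)\big).\label{eq:point}
\end{gather}
\end{lemma}
\begin{proof}
Since $\|g\|_{L^2}\lesssim n+\lambda$, interpolation and Young's inequality give
\[
\|g\|_{L^{7/3}}^{7/3}\lesssim\|g\|_{L^2}^{3/2}d^{5/6}\lesssim n^2+\lambda^2+d^{10/3}.
\]
Since $W^{4/3}\in L^{10/7}$, we have $\int|Q_k|^{4/3}|g|\lesssim\lambda^{3/2}d\lesssim\lambda^2+d^3$. Together with \eqref{eq:p1} and \eqref{eq:cross}, this proves \eqref{eq:L1}. Next, $\lambda_k^{-3/2}|f(Q_k)|$ concentrates at $x_k$ and has total integral $2\kappa m_0$ by \eqref{eq:kappa}. So \eqref{eq:point} follows from the continuity of $u^*$ and from $\eee^{-i\theta_k}u_0^*(x_k)=-i\eee^{-i\varphi_k}|u_0^*(x_k)|$.
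\end{proof}

We define the \emph{relative energy} by
\begin{equation}\label{eq:H}
H:=E(u)-E(u^*)+\la\Delta u^*+f(u^*),w\ra-KE(W).
\end{equation}

\begin{proposition}\label{prop:energy}
There exist $c,C>0$ such that
\begin{gather}
|H|\leq C\Big(d^2+n^2+\sum_k\lambda_k^{\frac32}|\sin\varphi_k|\Big)+o(\lambda^{\frac32}),\label{eq:H-upper}\\
c\,d^2+2m_0\sum_kb_k\lambda_k^{\frac32}\sin\varphi_k\leq H+C\big(|a^+|^2+|a^-|^2+n^2\big)+o(\lambda^{\frac32}).\label{eq:H-lower}
\end{gather}
\end{proposition}
\begin{proof}
By \eqref{eq:p3} and the boundedness of $u^*$,
\[
H+KE(W)=\int\tfrac12|\nabla w|^2-\big(F(u^*+w)-F(u^*)-f(u^*)\cdot w\big)=E(w)-\la f(w),u^*\ra+O(n^2).
\]
We expand $E(w)$ to second order at $\sum Q_k$. By \eqref{eq:p2} the remainder is $O(d^3)$. Each $Q_k$ is stationary, so \eqref{eq:cross} gives
\[
E(w)=KE(W)+\frac12\Big(d^2-\sum_k\la f'(Q_k)g,g\ra\Big)+O(\lambda^3)+o(d^2).
\]
Lemma~\ref{lem:source} gives
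\[
-\la f(w),u^*\ra=2m_0\sum_kb_k\lambda_k^{\frac32}\sin\varphi_k+o(\lambda^{\frac32})+O(n^2+d^3).
\]
This proves \eqref{eq:H-upper}. By \eqref{eq:orth} and \eqref{eq:hk},
\begin{equation}\label{eq:Pi}
\Pi(S_k^{-1}g)\lesssim|a^+|^2+|a^-|^2+\lambda^6.
\end{equation}
Apply Lemma~\ref{lem:coer} to $S_k^{-1}g$, with $\rho$ corresponding to disjoint balls of fixed radius around the points $z_k$. Sum over $k$ and add the integral of $|\nabla g|^2$ outside these balls. This yields \eqref{eq:H-lower}.
\end{proof}

\section{Modulation}
\subsection{Bounds on the modulation parameters}\label{ssec:basic}
Now $u(t)$ is a solution of \eqref{eq:nls}, decomposed as in Section~\ref{ssec:setting}. The function $w$ solves
\begin{equation}\label{eq:w}
\partial_tw=i\big(\Delta w+f(w)+G\big),\qquad G:=f(u^*+w)-f(u^*)-f(w).
\end{equation}
By \eqref{eq:p1} and \eqref{eq:p4}, the following bounds hold pointwise:
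\begin{equation}\label{eq:G}
|G|\lesssim|u^*|\big(|w|+|w|^{\frac43}\big),\qquad|G-f'(w)u^*|\lesssim|w|.
\end{equation}

\begin{lemma}\label{lem:mod}
We have
\begin{align}
\lambda_k^2|\theta_k'|+\lambda_k|\lambda_k'|+\lambda_k|z_k'|&\lesssim d+\lambda^{\frac32},\label{eq:mod}\\
\big|\lambda_k^2(a_k^\pm)'\mp\nu a_k^\pm\big|&\lesssim d^2+\lambda^{\frac32}.\label{eq:a}
\end{align}
\end{lemma}
\begin{proof}
The function $v:=S_k^{-1}w=W+h_k$ satisfies
\[
\lambda_k^2\partial_th_k=i(\Delta v+f(v))+i\lambda_k^2S_k^{-1}G-\lambda_k^2\theta_k'\,iv+\lambda_k\lambda_k'\Lambda v+\lambda_kz_k'\cdot\nabla v.
\]
By \eqref{eq:G}, $|\lambda_k^2S_k^{-1}G|\lesssim\lambda_k^{3/2}|v|^{4/3}+\lambda_k^2|v|$. Hence, for a fixed Schwartz function $Z$, \eqref{eq:p2} and \eqref{eq:hk} give
\[
\big\la Z,i(\Delta v+f(v))+i\lambda_k^2S_k^{-1}G\big\ra=\la Z,-i\cL h_k\ra+O(d^2+\lambda^{\frac32}),\qquad|\la Z,h_k\ra|\lesssim d+\lambda^3.
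\]
Taking $Z=Z_l$ and using \eqref{eq:orth}, we get a linear system for $(-\lambda_k^2\theta_k',\lambda_k\lambda_k',\lambda_kz_k')$ with matrix $\mathrm{Id}+o(1)$ and right-hand side $O(d+\lambda^{3/2})$. This is \eqref{eq:mod}. Now take $Z=\alpha^\pm$. In the last three terms $v$ can be replaced by $h_k$, since $\alpha^\pm$ is orthogonal to the kernel of $\cL$. Then \eqref{eq:alpha} and \eqref{eq:mod} give \eqref{eq:a}.
\end{proof}

\begin{lemma}\label{lem:cons}
The functions $n^2$ and $H$ are locally absolutely continuous, and
\begin{equation}\label{eq:cons}
|(n^2)'|\lesssim\lambda^{\frac32}+n^2+d^3,\qquad|H'|\lesssim\|\partial_tu^*\|_{L^\infty}\big(\lambda^{\frac32}+n^2+d^3\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $(n^2)'=2\la w,iG\ra$, so the first bound follows from \eqref{eq:G} and \eqref{eq:L1}. Let $v:=\partial_tu^*$. Then $\Delta u^*+f(u^*)=-iv$ and $\partial_tv=i(\Delta v+f'(u^*)v)$. Since $E(u)$ and $E(u^*)$ are conserved,
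\[
H'=-\dd t\la iv,w\ra=-\la v,f(u^*+w)-f(u^*)-f'(u^*)w\ra.
\]
We conclude by \eqref{eq:p2} and \eqref{eq:L1}.
\end{proof}

\subsection{A virial-type correction}
We will have $d\lesssim\lambda^{3/4}$, whereas the interaction with $u^*$ has size $\lambda^{3/2}$. So \eqref{eq:mod} is much too weak to detect this interaction. The next proposition provides parameters which do detect it.

\begin{proposition}\label{prop:slow}
For all $M\geq1$ and $\varepsilon>0$ there exists $\tau>0$ with the following property. Let $u$ be a solution on an interval $J$, decomposed according to \eqref{eq:decomp} and \eqref{eq:orth}. Suppose that for some positive $\mu\in C^1(J)$ we have, on $J$ and for all $k$,
\begin{gather}
|\mu'|\leq M\mu^{\frac12},\qquad M^{-1}\mu\leq\lambda_k\leq M\mu,\qquad d^2\leq M\mu^{\frac32},\qquad|a^\pm|\leq M\mu,\label{eq:hyp1}\\
t+\mu+|z_k-x_k|+\mu^{-\frac32}n^2\leq\tau.\label{eq:hyp2}
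\end{gather}
Then there exist $\xi_k,\psi_k\in C^1(J)$ such that
\begin{gather}
\big|\xi_k/\sqrt{\lambda_k}-1\big|+|\psi_k-\varphi_k|\leq\varepsilon,\label{eq:close}\\
|\xi_k'-b_k\cos\psi_k|\leq\varepsilon,\label{eq:xi}\\
\xi_k\psi_k'\geq-3b_k\sin\psi_k-\varepsilon.\label{eq:psi}
\end{gather}
\end{proposition}

\begin{proof}
We fix $k$ and drop it from the notation, so that $\lambda$ now stands for $\lambda_k$. A large number $R$ will be chosen in terms of $M$ and $\varepsilon$. Constants denoted by $C$ may depend on $M$ but not on $R$. The symbols $\lesssim$ and $O$ may depend on both, and $o(1)\to0$ as $\tau\to0$ for fixed $M$ and $R$. Set
\[
y:=x-z(t),\qquad\delta:=\mu^{\frac34},\qquad r:=\mu^{\frac9{20}},\qquad\rho:=r/\mu=\mu^{-\frac{11}{20}},
\]
\[
B:=\{|y|\leq r\},\qquad\wt B:=\{|y|\leq Rr\},\qquad\Omega:=\wt B\setminus B.
\]
By \eqref{eq:mod} and \eqref{eq:hyp1},
\begin{equation}\label{eq:speeds}
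r\big(|z'|+|r'|\big)\lesssim\mu^{\frac15}=o(1).
\end{equation}

Fix a smooth $\zeta:\bR\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define a radial function $q$ of $y$, and a function $\chi$, by
\[
\nabla q(y):=\zeta\Big(\frac{\log(|y|/r)}{\log R}\Big)y,\qquad\chi:=\frac15\Delta q.
\]
On $B$ we have $\nabla q=y$ and $\chi=1$, and both functions vanish outside $\wt B$. Differentiating, we find
\begin{equation}\label{eq:q}
|\nabla^2q|\leq C,\qquad\nabla^2q\geq-\frac C{\log R}\mathrm{Id},\qquad|y||\nabla\chi|+|y|^2|\Delta^2q|\leq\frac C{\log R}.
\end{equation}
The operator $\cA:=\nabla q\cdot\nabla+\frac12\Delta q$ is antisymmetric.

For a set $S\subset\bR^5$, let $\|v\|_S:=\|\nabla v\|_{L^2(S)}+\||y|^{-1}v\|_{L^2(S)}+\|v\|_{L^{10/3}(S)}$. Since $\rho^{-3/2}=\mu^{33/40}$,
\begin{equation}\label{eq:tails}
\|Q\|_{B^c}\lesssim\rho^{-\frac32}=o(\delta),\qquad\|Q_j\|_{\wt B}\lesssim\mu^{\frac32}r^{\frac32}=o(\delta^2)\quad\text{for }j\neq k.
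\end{equation}
Let $\wt g:=w-Q$. By the Hardy and Sobolev inequalities, for small $\tau$,
\begin{equation}\label{eq:local}
\|\wt g\|_{\wt B}+\|w\|_\Omega\leq C\delta.
\end{equation}
Finally, the right-hand side of the first inequality in \eqref{eq:L1} is $o(\delta^2)$. As $\lambda\ll r$, Lemma~\ref{lem:source} yields
\begin{equation}\label{eq:chi-f}
\int\chi\conj{f(w)}\,u^*=-2m_0b\lambda^{\frac32}(\sin\varphi+i\cos\varphi)+o(\delta^2).
\end{equation}

\textbf{Step 1. Definition of the parameters.}
Since $W\sim|y|^{-3}$ at infinity, $\||y|Q\|_{L^2(\wt B)}+\||y|^2\nabla Q\|_{L^2(\wt B)}\lesssim\mu^2\rho^{1/2}$. Thus
\begin{equation}\label{eq:125}
\begin{aligned}
&\int_{\wt B}\big(|Q|+|y||\nabla Q|+|\wt g|\big)\big(|\wt g|+|y||\nabla\wt g|\big)+\int_{B^c}|Q|^2\\
&\qquad\lesssim\mu^2\rho^{\frac12}\delta+r^2\delta^2+\mu^2\rho^{-1}\lesssim\mu^{\frac{12}5}.
\end{aligned}
\end{equation}
Consider the localized mass and the localized virial
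\[
m:=\int\chi|w|^2,\qquad V:=\frac12\la i\cA w,w\ra=-\frac12\int\nabla q\cdot\Im(\conj w\nabla w).
\]
Since $\Im(\conj Q\nabla Q)=0$, \eqref{eq:125} gives $m=m_0\lambda^2+O(\mu^{12/5})$ and $V=O(\mu^{12/5})$. We define
\[
\xi:=(m/m_0)^{\frac14},\qquad\omega:=\int\chi\,W_{\xi^2}(y)\,w.
\]
Then $\xi^2/\lambda=1+O(\mu^{2/5})$ and, again by \eqref{eq:125}, $\omega=\eee^{i\theta}m_0\lambda^2(1+O(\mu^{2/5}))$. Taking the branch of the argument close to $\theta$, we set
\[
\vartheta:=\arg\omega-\arcsin\frac V{|\omega|},\qquad\psi:=\vartheta-\theta_k^*,\qquad\wt Q:=\eee^{i\vartheta}W_{\xi^2}(y).
\]
Then $\vartheta=\theta+O(\mu^{2/5})$, which proves \eqref{eq:close}. The definition of $\vartheta$ says that
\begin{equation}\label{eq:J}
\cJ:=V-\la i\chi\wt Q,w\ra=0,\qquad\text{and we have}\quad\la\chi\wt Q,w\ra=m_0\lambda^2(1+o(1)).
\end{equation}
The bubble $\wt Q$ obeys the same pointwise bounds as $Q$, so $\|\wt Q\|_{B^c}=o(\delta)$. The difference $D:=Q-\wt Q$ is radial in $y$, and by scaling
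\begin{equation}\label{eq:D}
\|D\|_\cE+\mu^{-1}\big\||D|+|y||\nabla D|\big\|_{L^2}+\mu^{-\frac9{14}}\|D\|_{L^{7/3}}\lesssim\mu^{\frac25}.
\end{equation}

Below we differentiate $m$ and $V$ by the usual local mass and virial identities. They hold for $H^1$ solutions by mollification in $x$, because $\nabla w\in L^2_tL^{10/3}_x$ and $f(w)+G\in L_t^\infty L_x^{10/7}$ locally in time. The resulting derivatives are continuous, so $\xi$ and $\psi$ are of class $C^1$.

\textbf{Step 2. The scale.}
From \eqref{eq:w},
\[
m'=\int\partial_t\chi\,|w|^2+2\int\nabla\chi\cdot\Im(\conj w\nabla w)+2\la\chi w,iG\ra.
\]
The first two integrands are supported in $\Omega$. By \eqref{eq:speeds} and \eqref{eq:local}, the first integral is $O((|z'|+|r'|)r\delta^2)=o(\delta^2)$. By \eqref{eq:q}, the second is at most $C\delta^2/\log R$ in absolute value. By \eqref{eq:G}, \eqref{eq:euler} and \eqref{eq:chi-f},
\[
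\la\chi w,iG\ra=\la\chi f(w),iu^*\ra+O(n^2)=2m_0b\lambda^{\frac32}\cos\varphi+o(\delta^2).
\]
Since $m'=4m_0\xi^3\xi'$, we obtain
\begin{equation}\label{eq:xi-R}
|\xi'-b\cos\psi|\leq\frac C{\log R}+o(1).
\end{equation}

\textbf{Step 3. The equation for the phase.}
Integration by parts gives
\[
\la\cA w,\Delta w+f(w)\ra=\int-\nabla^2q(\nabla w,\nabla w)+\tfrac14\Delta^2q\,|w|^2+\chi|w|^{\frac{10}3}.
\]
We view $\cJ$ as a function of $(w,\vartheta,\xi,z,r)$ and differentiate the identity $\cJ=0$ in time. This gives
\begin{equation}\label{eq:phase}
\vartheta'\la\chi\wt Q,w\ra=P-\la\cA w-\chi\wt Q,G\ra-\frac{2\xi'}\xi\la i\chi\Lambda\wt Q,w\ra-r'\partial_r\cJ-z'\cdot\partial_z\cJ,
\end{equation}
where
\[
P:=\int\nabla^2q(\nabla w,\nabla w)-\tfrac14\Delta^2q\,|w|^2-\chi|w|^{\frac{10}3}-\nabla(\chi\wt Q)\cdot\nabla w+\chi\wt Q\cdot f(w).
\]

We claim that the last three terms of \eqref{eq:phase} are $o(\delta^2)$. By \eqref{eq:125} and $|\vartheta-\theta|\lesssim\mu^{2/5}$, we have $\la i\chi\Lambda\wt Q,w\ra=O(\mu^{12/5})$. By \eqref{eq:xi-R}, $|\xi'/\xi|\lesssim\mu^{-1/2}$. So the first of these terms is $O(\mu^{19/10})$.

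For the other two, by \eqref{eq:speeds} it suffices to show that
\begin{equation}\label{eq:dJ}
|\partial_r\cJ|+|\partial_z\cJ|\lesssim r\delta^2.
\end{equation}
The functions $\partial_r\nabla q$ and $r\partial_r\chi$ are bounded and supported in $\Omega$. With \eqref{eq:local}, this gives the bound on $\partial_r\cJ$. Next,
\[
\partial_z\cJ=\frac12\int\nabla^2q\;\Im(\conj w\nabla w)-\int\chi\,\Im\big(\conj{\wt Q}\nabla w\big).
\]
Replacing $\nabla^2q$ by $\chi\,\mathrm{Id}$ changes the integrand only on $\Omega$ and costs $O(r\delta^2)$. Put $\wt h:=w-\wt Q=D+\wt g$. After an integration by parts, the terms linear in $\wt h$ cancel outside $\Omega$:
\[
\partial_z\cJ=\frac12\int\chi\,\Im\big(\conj{\wt h}\nabla\wt h\big)+\frac12\int\nabla\chi\;\Im\big(\conj{\wt Q}\,\wt h\big)+O(r\delta^2).
\]
The second integral is $O(r\delta^2)$. In the first, $\int\chi\Im(\conj D\nabla D)=0$ by radial symmetry. By \eqref{eq:D} and \eqref{eq:local}, the remaining terms are $O(\mu^{7/5}\delta+r\delta^2)=O(r\delta^2)$. This proves \eqref{eq:dJ} and the claim.

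We turn to the term containing $G$. We have $\|\cA w-\chi\wt Q\|_{L^2}\lesssim\mu+r\delta\lesssim\mu$. Hence, by \eqref{eq:G}, replacing $G$ by $f'(w)u^*$ costs $O(\mu n)=o(\delta^2)$. By \eqref{eq:euler},
\[
f'(w)\cA w=\nabla q\cdot\nabla(f(w))+\tfrac76\Delta q\,f(w).
\]
Integrating by parts, and using $|\nabla q\cdot\nabla u^*|\lesssim r$ and $\|f(w)\|_{L^1}\lesssim\delta^2$, we get
\[
\la\cA w,f'(w)u^*\ra=\big\la f(w),\tfrac56\chi u^*-\nabla q\cdot\nabla u^*\big\ra=\tfrac56\la\chi f(w),u^*\ra+o(\delta^2).
\]
By \eqref{eq:L1} and \eqref{eq:D}, $\|w\|_{L^{7/3}}\lesssim\mu^{9/14}$ and $\|w-\wt Q\|_{L^{7/3}(\wt B)}=o(\mu^{9/14})$. H\"older's inequality thus gives
\[
\la\chi\wt Q,f'(w)u^*\ra=\la\chi w,f'(w)u^*\ra+o(\delta^2)=\tfrac73\la\chi f(w),u^*\ra+o(\delta^2).
\]
Since $\frac56-\frac73=-\frac32$, \eqref{eq:phase} and \eqref{eq:chi-f} imply
\begin{equation}\label{eq:phase2}
\vartheta'\la\chi\wt Q,w\ra=P-3m_0b\lambda^{\frac32}\sin\varphi+o(\delta^2).
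\end{equation}

\textbf{Step 4. The sign of $P$.}
By \eqref{eq:q}, \eqref{eq:local} and $\|\wt Q\|_\Omega=o(\delta)$, the contribution of $\Omega$ to $P$ is at least $-C\delta^2/\log R-o(\delta^2)$. The contribution of $B$ is
\[
P_B:=\int_B\nabla(w-\wt Q)\cdot\nabla w-(w-\wt Q)\cdot f(w).
\]
This expression is Lipschitz in $w$ on bounded sets for $\|\cdot\|_B$. By \eqref{eq:tails}, we can replace $w$ by $Q+g$ at the cost of $o(\delta^2)$. Then \eqref{eq:p2} gives
\begin{align*}
P_B={}&\int_B\nabla(D+g)\cdot\nabla Q-(D+g)\cdot f(Q)\\
&+\int_B\nabla D\cdot\nabla g-D\cdot f'(Q)g\\
&+\int_B|\nabla g|^2-g\cdot f'(Q)g\;+\;o(\delta^2).
\end{align*}
Since $\|Q\|_{B^c}+\|D\|_{B^c}=o(\delta)$, the first two integrals can be extended to $\bR^5$ at the cost of $o(\delta^2)$. The first one then vanishes, because $Q$ is stationary. Because $\wt Q=Q-D$ is stationary as well, the second one becomes
\[
\la f(Q)-f(Q-D)-f'(Q)D,g\ra=O\big(\|D\|_\cE^2\,\delta\big)=O\big(\mu^{\frac45}\delta\big)=o(\delta^2).
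\]
In the third integral, the potential term over $B^c$ is $o(\delta^2)$. So this integral is at least $-o(\delta^2)$, by Lemma~\ref{lem:coer} with radius $r/\lambda$, \eqref{eq:Pi} and $|a^\pm|^2\lesssim\mu^2$.

We have shown that $P\geq-C\delta^2/\log R-o(\delta^2)$. With \eqref{eq:J} and \eqref{eq:phase2}, this gives
\[
\xi\psi'\geq-3b\sin\psi-\frac C{\log R}-o(1).
\]
In this inequality and in \eqref{eq:xi-R}, we choose first $R$ large and then $\tau$ small.
\end{proof}

\section{Bootstrap}
The functions $Z_0,\ldots,Z_6,\alpha^+,\alpha^-$ are linearly independent, so we can fix $Y\in C_c^\infty$ with
\[
\la Z_l,Y\ra=\la\alpha^-,Y\ra=0,\qquad\la\alpha^+,Y\ra=1.
\]
For small $T>0$ and $s\in\bR^K$ with $|s|\leq2T^2$, we consider the solution with initial data
\begin{equation}\label{eq:data}
u(T)=u^*(T)+\sum_k\eee^{i\theta_k^*}(W+s_kY)_{(b_kT)^2}(\cdot-x_k).
\end{equation}
By \eqref{eq:hk}, the parameters $(\theta_k^*,(b_kT)^2,x_k)$ satisfy \eqref{eq:orth} up to an error $O(T^6)$. After adjusting them we have, at time $T$,
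\begin{equation}\label{eq:initial}
|\varphi_k|+\Big|\frac{\sqrt{\lambda_k}}{b_kT}-1\Big|+\frac{|z_k-x_k|}{T^2}+|a^-|+|a^+-s|\lesssim T^6,\qquad d+n\lesssim T^2.
\end{equation}
The bootstrap assumptions are
\begin{gather}
|\varphi_k|\leq1,\qquad\Big|\frac{\sqrt{\lambda_k}}{b_kt}-1\Big|\leq\frac12,\qquad d\leq t^{\frac32},\qquad|z_k-x_k|\leq t^{\frac14},\qquad|a^-|\leq t^2,\qquad n\leq t,\label{eq:boot}\\
|a^+|\leq t^2.\label{eq:boot-plus}
\end{gather}

\subsection{Closing the bootstrap}
\begin{proposition}\label{prop:boot}
For every $\eta>0$ there exists $T_\eta>0$ with the following property. If $0<T<T_1\leq T_\eta$ and the solution with data \eqref{eq:data} satisfies \eqref{eq:boot} and \eqref{eq:boot-plus} on $[T,T_1]$, then on this interval
\begin{gather}
|\varphi_k|+\Big|\frac{\sqrt{\lambda_k}}{b_kt}-1\Big|+t^{-\frac32}d\leq\eta,\label{eq:better}\\
|z_k'|\lesssim t^{-\frac12},\qquad|z_k-x_k|\lesssim t^{\frac12},\qquad|a^-|\leq\tfrac12t^2,\qquad n\lesssim t^2,\label{eq:better2}
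\end{gather}
with constants independent of $\eta$ and $T$. Moreover,
\begin{equation}\label{eq:transverse}
\dd t\big(|a^+|^2-t^4\big)>0\qquad\text{whenever }|a^+(t)|=t^2.
\end{equation}
\end{proposition}
\begin{proof}
Here $o(1)\to0$ as $T_\eta\to0$.

\textbf{Step 1.}
Integrating \eqref{eq:mod} gives the bounds on $z_k$. The first inequality in \eqref{eq:cons}, \eqref{eq:initial} and Gronwall's lemma give $n\lesssim t^2$. By \eqref{eq:a},
\[
\pm\dd t|a^\pm|^2\geq ct^{-4}|a^\pm|^2-Ct^{-1}|a^\pm|.
\]
With the plus sign, this proves \eqref{eq:transverse}. With the minus sign, it shows that $|a^-|$ is decreasing whenever it equals $\frac12t^2$. Hence \eqref{eq:better2} holds.

\textbf{Step 2.}
The hypotheses of Proposition~\ref{prop:slow} hold with $\mu=t^2$, a fixed $M$ and $\tau=o(1)$. Let $\sigma>0$ be small. We apply this proposition with $\varepsilon$ much smaller than $\sigma$. By \eqref{eq:initial} and \eqref{eq:close}, $\psi_k(T)>-\sigma$. By \eqref{eq:psi}, $\psi_k'>0$ whenever $\psi_k=-\sigma$. Therefore
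\begin{equation}\label{eq:lower}
\varphi_k\geq-2\sigma\qquad\text{on }[T,T_1],\text{ for every }k.
\end{equation}

\textbf{Step 3.}
By \eqref{eq:H-upper} and \eqref{eq:initial}, $H(T)=o(T^3)$. Since $\partial_tu^*\in L^1_tL_x^\infty$, \eqref{eq:cons} gives $H(t)=o(t^3)$. Thus \eqref{eq:H-lower} becomes
\[
c\,d^2+2m_0\sum_kb_k\lambda_k^{\frac32}\sin\varphi_k\leq o(t^3).
\]
By \eqref{eq:lower}, each term of the sum is at least $-C\sigma t^3$. All the scales are comparable to $t^2$ and $|\varphi_k|\leq1$, so
\[
d^2\lesssim\sigma t^3,\qquad|\varphi_k|\lesssim\sigma\quad\text{for every }k.
\]
Now \eqref{eq:xi} gives $\xi_k'=b_k+O(\sigma)$, and $\xi_k(T)=b_kT(1+O(\sigma))$. Integrating, we find $\sqrt{\lambda_k}=b_kt(1+O(\sigma))$. For $\sigma$ small in terms of $\eta$, this is \eqref{eq:better}.
\end{proof}

\subsection{Choice of the initial data by a topological argument}
\begin{proposition}\label{prop:shoot}
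There exists $T_0>0$ such that for every $T\in(0,T_0)$ and some $|s|\leq2T^2$, the solution with data \eqref{eq:data} exists on $[T,T_0]$ and satisfies \eqref{eq:boot} and \eqref{eq:boot-plus} there.
\end{proposition}
\begin{proof}
Take $T_0\leq T_{1/4}$ small. As long as \eqref{eq:boot-plus} holds, Proposition~\ref{prop:boot} strictly improves each bound in \eqref{eq:boot}. These bounds keep $u(t)$ within $H^1$ distance $O(T_0^{3/2})$ of the set of sums $u^*(t)+\sum Q_k$ with $t\in[T,T_0]$ and parameters as in \eqref{eq:boot}. This set is compact, so Lemma~\ref{lem:cauchy} allows us to continue the solution. Hence the solution and \eqref{eq:boot} persist until $T_0$ or until the first time $t(s)\geq T$ at which $|a^+(t)|\geq t^2$.

Suppose that $t(s)<T_0$ for all $|s|\leq2T^2$. By \eqref{eq:transverse} and continuous dependence on the data, $t(s)$ is continuous. So
\[
s\mapsto\frac{a^+(t(s))}{|a^+(t(s))|}
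\]
is a continuous map from a closed ball of $\bR^K$ to the unit sphere. On the boundary of the ball, \eqref{eq:initial} shows that $t(s)=T$ and $a^+(T)=s+O(T^6)$. The restriction of the map to the boundary is thus homotopic to $s\mapsto s/|s|$. This contradicts Brouwer's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $t_j\to0^+$, and let $u_j$ be given by Proposition~\ref{prop:shoot} with $T=t_j$. Put $w_j:=u_j-u^*$. These functions are uniformly bounded in $H^1$.

Let $\phi_L$ be a cut-off equal to $0$ for $|x|\leq L$ and to $1$ for $|x|\geq2L$, with $|\nabla\phi_L|\lesssim L^{-1}$. By \eqref{eq:w} and \eqref{eq:G},
\[
\Big|\dd t\int\phi_L|w_j|^2\Big|\lesssim L^{-1}+\sup_{t\in[0,T_0],\ |x|\geq L}|u^*(t,x)|,
\]
and the right-hand side tends to $0$ as $L\to\infty$. Since $\|w_j(t_j)\|_{L^2}\to0$, Rellich's theorem shows that a subsequence of $u_j(T_0)$ converges strongly in $L^2$ and weakly in $H^1$. Let $u$ be the solution which takes the limit as its value at time $T_0$.

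Fix $t_*\in(0,T_0)$. For $j$ large and $t\in[t_*,T_0]$, the functions $u_j(t)$ belong to the closed $\eta_0$-neighborhood in $H^1$ of a compact set independent of $j$, where $\eta_0$ is the constant of Lemma~\ref{lem:cauchy}. This neighborhood is weakly sequentially closed. Applying Lemma~\ref{lem:cauchy} finitely many times, we see that $u$ exists on $[t_*,T_0]$ and that $u_j(t)\to u(t)$ in $L^2$, hence weakly in $H^1$. So $u$ is defined on $(0,T_0]$.

By \eqref{eq:better2} and the Arzel\`a--Ascoli theorem, we may assume that the centers $z_{k,j}$ converge locally uniformly on $(0,T_0]$ to functions $z_k=x_k+O(t^{1/2})$. For each $\eta>0$ and $t_j\leq t\leq\min(T_\eta,T_0)$, Proposition~\ref{prop:boot} gives
\[
\Big\|u_j(t)-u^*(t)-\sum_k\eee^{i\theta_k^*}W_{(b_kt)^2}(\cdot-z_{k,j}(t))\Big\|_{H^1}\lesssim\eta+t^{\frac32}.
\]
This bound passes to the weak limit. Since $u^*(t)\to u_0^*$ in $H^1$ and $\eta$ is arbitrary, we obtain \eqref{eq:main}.
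\end{proof}

\section{Universality of the rate and of the phase}
In this section $K=1$ and $u$ is as in Theorem~\ref{thm:rigid}. We drop the index $k$. Adjusting the parameters so that \eqref{eq:orth} holds changes $\theta$ (modulo $2\pi$) and $\log\lambda$ by quantities tending to $0$, so it affects neither the hypothesis nor the conclusion. The quantity \eqref{eq:small} tends to $0$ as $t\to0^+$, and we decrease $T_0$ when needed. Let
\[
\conj\lambda(t):=\sup_{0<s\leq t}\lambda(s),\qquad\conj d(t):=\sup_{0<s\leq t}d(s),\qquad\conj a(t):=\sup_{0<s\leq t}|a^+(s)|.
\]
Comparing the remainder with past maxima in this way follows \cite{J-speed}.

\begin{lemma}\label{lem:apriori}
As $t\to0^+$,
\[
|a^\pm|\lesssim\conj\lambda,\qquad d^2\lesssim\conj\lambda^{\frac32},\qquad n^2=o\big(\conj\lambda^{\frac32}\big),\qquad\lambda^{\frac32}\sin\varphi\leq o\big(\conj\lambda^{\frac32}\big).
\]
\end{lemma}
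\begin{proof}
The functions $n$, $a^\pm$ and, by \eqref{eq:H-upper}, $H$ tend to $0$ as $t\to0^+$. Integrating \eqref{eq:cons} from $0$, and \eqref{eq:a} for $a^-$, we get
\begin{equation}\label{eq:past}
n^2+|H|=o\big(\conj\lambda^{\frac32}+\conj d^{\,2}\big),\qquad|a^-|\lesssim\conj\lambda^{\frac32}+\conj d^{\,2}.
\end{equation}
Inserting this in \eqref{eq:H-lower} and taking the supremum over earlier times gives
\begin{equation}\label{eq:dbar}
\conj d^{\,2}\lesssim\conj a^2+\conj\lambda^{\frac32}.
\end{equation}
We claim that $\conj a\leq\conj\lambda$ for small $t$. All the assertions then follow from \eqref{eq:past}, \eqref{eq:dbar} and \eqref{eq:H-lower}.

If the claim fails, there exist arbitrarily small $t_1$ with $a_1:=|a^+(t_1)|=\conj a(t_1)>\conj\lambda(t_1)$. Let $[t_1,t_2]\subset(0,T_0]$ be the maximal interval on which $|a^+|=\conj a$ and $\conj\lambda\leq2a_1$. On this interval $\conj\lambda\leq2|a^+|$, so $\conj d^{\,2}\lesssim|a^+|^{3/2}$ by \eqref{eq:dbar}. If $T_0$ is small, \eqref{eq:a} and \eqref{eq:mod} yield
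\[
\lambda^2\dd t|a^+|\geq\frac\nu2|a^+|,\qquad\frac{|\lambda'|}\lambda\lesssim\frac{|a^+|^{\frac34}}{\lambda^2}\lesssim|a^+|^{-\frac14}\dd t|a^+|.
\]
Thus $|a^+|$ is strictly increasing and $|\log(\lambda/\lambda(t_1))|\lesssim\conj a(T_0)^{3/4}$. In particular $\lambda\leq\frac32a_1$, and it follows that $t_2=T_0$. But then
\[
|a^+(T_0)|\geq a_1\exp\Big(\frac{\nu(T_0-t_1)}{8a_1^2}\Big).
\]
The right-hand side tends to infinity as $t_1\to0$, because $a_1\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
For small $\mu>0$, let $t(\mu)$ be the first time at which $\lambda=\mu$. Note that $t(\mu)\to0$ as $\mu\to0$. We fix a small $\eta>0$, then a large $L$ depending on $\eta$, then a small $\varepsilon$ depending on $\eta$ and $L$.

Let $J$ be the largest subinterval of $(0,t(4\mu)]$ which contains $t(\mu)$ and on which $\lambda\geq\mu/L$. At its left endpoint $\lambda=\mu/L$, and $\conj\lambda\leq4\mu$ on $J$. By Lemma~\ref{lem:apriori}, for all sufficiently small $\mu$ we can apply Proposition~\ref{prop:slow} on $J$, with the constant function $\mu$ and with $M$ depending on $L$. The same lemma gives $\sin\psi\leq2\varepsilon$ on $J$. After subtracting a multiple of $2\pi$, we may assume by continuity that
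\[
-\pi-3\varepsilon\leq\psi\leq3\varepsilon\qquad\text{on }J.
\]

Let $t_1<t(\mu)$ be the first time in $J$ at which $\xi=2\sqrt{\mu/L}$. Then $\xi'(t_1)\geq0$, so \eqref{eq:xi} implies $\psi(t_1)\geq-\frac{2\pi}3$. Whenever $\psi\in[-\frac{2\pi}3,-\eta]$, \eqref{eq:psi} and \eqref{eq:xi} give
\[
\xi\psi'\geq b\eta,\qquad\frac{|\xi'|}\xi\leq\frac{2b}\xi\leq\frac2\eta\psi'.
\]
Hence, after $t_1$, the function $\psi$ increases as long as it is below $-\eta$, and it cannot cross this level downwards. If we had $\psi<-\eta$ on all of $[t_1,t(\mu)]$, then
\[
\xi(t(\mu))\leq2\sqrt{\mu/L}\;\eee^{2\pi/\eta}<\tfrac12\sqrt\mu
\]
for $L$ large, contradicting \eqref{eq:close}. Therefore $|\psi|\leq\eta$ for all $t\in J$ with $t\geq t(\mu)$.

For such $t$, \eqref{eq:xi} gives $|\xi'-b|\leq b\eta$. In particular $\lambda$ cannot return to $\mu/L$, so $J$ contains $[t(\mu),t(4\mu)]$. On this interval,
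\begin{equation}\label{eq:window}
|\eee^{i\varphi}-1|\lesssim\eta,\qquad\big|\sqrt{\lambda(t)}-\sqrt\mu-b\,(t-t(\mu))\big|\lesssim\eta\sqrt\mu.
\end{equation}
Taking $t=t(4\mu)$, we get $b\,(t(4\mu)-t(\mu))=(1+O(\eta))\sqrt\mu$. We apply this with $4^{-j}\mu$ in place of $\mu$ and sum over $j\geq1$, which gives $b\,t(\mu)=(1+O(\eta))\sqrt\mu$. Then \eqref{eq:window} shows that $\sqrt{\lambda(t)}=(1+O(\eta))bt$ and $\eee^{i\varphi(t)}=1+O(\eta)$ for all small $t$. Since $\eta$ is arbitrary, the theorem is proved.
\end{proof}

\appendix
\section{Cauchy theory}\label{sec:cauchy}
\subsection{Solutions in the energy space}
We use the following form of the local theory; see \cite{CW}, \cite[Section 4.5]{Cazenave} and \cite[Section 2]{KM}. For an interval $I\ni0$, let $X(I):=L^{14/3}(I;L^{70/29})$. There is an absolute constant $\delta_0>0$ such that, if $u_0\in H^1$ and $\|\nabla\eee^{it\Delta}u_0\|_{X(I)}\leq\delta\leq\delta_0$, then \eqref{eq:nls} has a unique solution $u\in C(I;H^1)$ with $u(0)=u_0$ and $\|\nabla u\|_{X(I)}\leq2\delta$. This solution depends continuously on $u_0$ and conserves mass and energy. Both $u$ and $\nabla u$ belong to all the Strichartz spaces, including the endpoint one \cite{KT}.

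\begin{lemma}\label{lem:cauchy}
There exists $\eta_0>0$ with the following property. For every compact set $\cK\subset H^1$ there is $\tau>0$ such that the solution with data $u_0$ exists on $[-\tau,\tau]$ whenever $\dist_{H^1}(u_0,\cK)\leq\eta_0$. Any two such solutions satisfy
\[
\sup_{|t|\leq\tau}\|u(t)-v(t)\|_{L^2}\lesssim\|u_0-v_0\|_{L^2}.
\]
\end{lemma}
\begin{proof}
By compactness, $\|\nabla\eee^{it\Delta}u_0\|_{X([-\tau,\tau])}\to0$ as $\tau\to0$, uniformly for $u_0\in\cK$. By the Strichartz estimates, this norm is $O(\eta_0)$ on the $\eta_0$-neighborhood of $\cK$ when $\tau$ is small. This gives existence. By the H\"older and Sobolev inequalities,
\[
\|f(u)-f(v)\|_{L^2L^{10/7}}\lesssim\big(\|\nabla u\|_X+\|\nabla v\|_X\big)^{\frac43}\|u-v\|_X.
\]
The difference bound now follows from the Strichartz estimates.
\end{proof}

\subsection{Regularity of the profile}
Since $f$ is not smooth, we differentiate the equation in time, following Kato \cite{Kato}.

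\begin{lemma}\label{lem:background}
For $u_0^*\in H^4$ there exist $T^*>0$ and a solution $u^*\in C([0,T^*];H^3)$ of \eqref{eq:nls} with $u^*(0)=u_0^*$ and
\[
u^*\in L^\infty H^4,\qquad\partial_tu^*\in L^\infty H^2\cap L^2L^\infty,\qquad\partial_t^2u^*\in L^\infty L^2.
\]
\end{lemma}
\begin{proof}
Since $f\in C^2$, $H^3\subset L^\infty$ and $H^2\subset L^4$, the map $f$ sends bounded sets of $H^3$ to bounded sets of $H^2$. Thus $u_1:=i(\Delta u_0^*+f(u_0^*))\in H^2$. Consider the set of functions $v$ on $[0,T^*]$ such that $v(0)=u_0^*$, $\partial_tv(0)=u_1$ and
\[
\|v\|_{L^\infty H^4}+\|\partial_tv\|_{L^\infty H^2}+\|\partial_t^2v\|_{L^\infty L^2}\leq M.
\]
It is complete for the $L^\infty L^2$ distance. For $v$ in this set, $\|v(t)-u_0^*\|_{H^3}\leq C_Mt^{1/2}$ by interpolation, and
\[
\partial_t^2f(v)=f'(v)\partial_t^2v+f''(v)(\partial_tv,\partial_tv)
\]
is bounded by $C_M$ in $L^2$. Hence, if $T^*$ is small in terms of $M$, the norms $\|f(v)\|_{L^\infty H^2}$, $\|\partial_tf(v)\|_{L^\infty L^2}$ and $\|\partial_t^2f(v)\|_{L^1L^2}$ are bounded by a constant depending only on $u_0^*$.

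Let $\wt v$ solve $i\partial_t\wt v+\Delta\wt v+f(v)=0$ with data $u_0^*$. Then $\partial_t^2\wt v$ solves the linear equation with source $\partial_t^2f(v)$ and data $i(\Delta u_1+f'(u_0^*)u_1)\in L^2$. So it is bounded in $L^\infty L^2\cap L^2L^{10/3}$, independently of $M$. The identities
\[
\Delta\partial_t\wt v=-i\partial_t^2\wt v-\partial_tf(v),\qquad\Delta\wt v=-i\partial_t\wt v-f(v)
\]
then bound $\partial_t\wt v$ in $H^2$ and $\wt v$ in $H^4$. For $M$ large and $T^*$ small, the map $v\mapsto\wt v$ therefore preserves our set. It is a contraction, since $f$ is Lipschitz on bounded subsets of $\bC$.

Let $u^*$ be the fixed point. We have $\partial_tf(u^*)\in L^\infty L^{10/3}$, so the first identity above gives $\partial_tu^*\in L^2W^{2,10/3}\subset L^2L^\infty$.
\end{proof}

\end{document}
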